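\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sol}{Sol}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
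\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\la}{\mathrm{la}}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}

\title{Casselman's comparison theorem for locally analytic representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E50, 17B56, 12H25}

\begin{document}

\begin{abstract}
We prove a $p$-adic version of Casselman's comparison conjecture for all parabolic subalgebras: for holonomic modules defined over $\ol{\Q}$, Arens--Michael completion commutes with $\fn$-homology. We deduce that, under a Diophantine condition on the weights, the derived Jacquet modules of Orlik--Strauch representations are Hausdorff and admissible and satisfy a geometric lemma. For the principal series and the Borel subgroup of a split group, we determine exactly which infinitesimal characters are allowed.
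\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a prime $p$ and finite extensions $\Q_p\subseteq F\subseteq E$. Let $G$ be the group of $F$-points of a connected reductive group over $F$.

\subsection{Motivation and background}

Let $Q=LN$ be a parabolic subgroup of $G$. The smooth representation theory of $G$ rests on two facts about the Jacquet functor $V\mapsto V_N$: it preserves admissibility, and on induced representations it is computed by the geometric lemma of Bernstein--Zelevinsky \cite{BZ77}. For locally analytic representations in the sense of Schneider--Teitelbaum \cite{ST03}, the functor is not exact, and its derived functors are built from the homology of the Lie algebra $\fn$ of $N$. These homology groups are quotients of topological vector spaces by subspaces which have no evident reason to be closed. This leads to the following question:

\begin{center}
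\emph{Is the $\fn$-homology of a representation Hausdorff,\\ and can it be computed from an algebraic module over the Lie algebra?}
\end{center}

For Casselman--Wallach representations of real groups, a positive answer is known as Casselman's comparison conjecture. For minimal parabolic subalgebras, see Hecht--Taylor \cite{HT98}, Bunke--Olbrich \cite{BO97} and Li--Liu--Yu \cite{LLY21}. Minimal globalisations are treated by Bratten \cite{Bra98}, and a proof of the conjecture is the subject of a recent preprint of Xiao--Yu \cite{XY26}. Non-minimal parabolics are the hard case, because the homology is then infinite-dimensional.

For $p$-adic groups, the derived Jacquet modules $H_i(N,V)$ were introduced by Kohlhaase \cite{Koh11}, who used them to define supercuspidality and to study extensions between principal series. Orlik--Schraen \cite{OSc14} computed the Hausdorff quotient of $H_0$ for the irreducible representations constructed by Orlik--Strauch \cite{OS15}, and Lee \cite{Lee23} has derived Emerton's finite slope Jacquet functor, which is a different functor. As far as we know, the question above has remained open in general rank, even for principal series.

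Some hypothesis is needed. For $\mathrm{SL}_2$, a generator of $\fn$ acts on the principal series of weight $a$, near the fixed point of $N$, by
\[
x^2\partial_x-ax\colon\quad x^k\mapsto (k-a)x^{k+1}\;.
\]
The answer therefore depends on how well $a$ is approximated by integers, as in Clark's theorem on $p$-adic differential equations \cite{Cla66}. Bitoun--Bode \cite{BiB21} found the same condition in their study of coadmissible extensions of meromorphic connections. We show that, for a large class of modules and for all parabolics, these small denominators are the only obstruction.

\subsection{Completions and Jacquet modules}

Write $\fg=\Lie(G)\otimes_F E$, and likewise $\fq=\fl\oplus\fn$. The \emph{Arens--Michael envelope} $\wh{U}(\fg)$ is the algebra of entire power series in a basis of $\fg$. It is also the algebra of locally analytic distributions on $G$ supported at the identity. For a finitely generated $U(\fg)$-module $M$, we put
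\[
\wh{M}=\wh{U}(\fg)\otimes_{U(\fg)}M\;.
\]
This Fr\'echet space takes the place of the globalisation of a Harish-Chandra module.

For a locally analytic representation $V$ of $Q$ on an $E$-vector space of compact type, we put
\[
H_i(N,V)=H_i(\fn,V)_N
\]
and give it the quotient topology from the space of Chevalley--Eilenberg cycles; compare \cite{Koh11}. We never pass to Hausdorff quotients. In particular, the assertion that $H_i(N,V)$ is admissible includes the assertion that it is Hausdorff.

Let $P$ be a second parabolic subgroup. Let $\cO^P$ be the category of finitely generated $U(\fg)$-modules with a compatible, locally finite, locally analytic action of $P$. To $M\in\cO^P$ and a smooth admissible representation $\pi$ of the Levi quotient of $P$, the construction of \cite{OS15}, \cite{AS22} attaches an admissible representation $\cF_P^G(M,\pi)$, which we recall in \S\ref{subsect:os}. Verma modules give the principal series.

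A number $a\in\ol{E}$ is \emph{of positive type} if there is $C\geq 1$ such that
\[
|a-k|\geq C^{-1-|k|_\infty}\qquad\text{for all integers }k\neq a\;.
\]
All algebraic numbers are of positive type. Let $\Lambda(M)\subseteq\ol{E}$ be the additive group generated by the numbers $\langle\lambda,\alpha^\vee\rangle$, where $\alpha$ runs over the roots of $\fg_{\ol{E}}$ and $\lambda$ over the generalised weights of $M_{\ol{E}}$, both for a Cartan subalgebra contained in $\fp_{\ol{E}}$. As these Cartan subalgebras are conjugate, the choice does not matter. We call $M$ \emph{Diophantine} if all elements of $\Lambda(M)$ are of positive type. This holds, for example, if the weights of $M$ are integral.

\subsection{Main results}

There are three groups of results: a comparison theorem for Lie algebras, its consequences for representations of $G$, and a converse.

\subsubsection{The comparison theorem}

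A module is \emph{holonomic} if it is built from global sections of holonomic twisted $\cD$-modules on the flag variety, see \S\ref{subsect:hol}. Harish-Chandra modules and modules in category $\cO$ are examples.

\begin{thm}[Theorem \ref{thm:comp}, Proposition \ref{prop:alg}]\label{thm:intro-comp}
Let $M$ be a holonomic $U(\fg)$-module such that $M_{\ol{E}}$ is defined over $\ol{\Q}$. For every parabolic subalgebra $\fq=\fl\oplus\fn$ and every $i$, the $U(\fl)$-module $H_i(\fn,M)$ is finitely generated, the space $H_i(\fn,\wh{M})$ is Hausdorff, and the natural map
\[
\wh{U}(\fl)\otimes_{U(\fl)}H_i(\fn,M)\rightarrow H_i(\fn,\wh{M})
\]
is a topological isomorphism.
\end{thm}

\begin{rem}
The module may have irregular singularities, and $\fq$ need not be defined over $\ol{\Q}$. Theorem \ref{thm:comp} does not even require holonomicity: it only asks for a $b$-function with exponents of positive type.
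\end{rem}

\subsubsection{Jacquet modules}

Fix a maximal split torus $S\subseteq L$. Choose representatives $w_1,\dots,w_n$ of $Q\backslash G/P$ with $S\subseteq{}^{w_j}P=w_jPw_j^{-1}$, ordered so that $Qw_1P\cup\dots\cup Qw_jP$ is open for all $j$.

\begin{thm}[Theorem \ref{thm:jacquet}]\label{thm:intro-jacquet}
Let $M\in\cO^P$ be Diophantine and let $V=\cF_P^G(M,\pi)$. For every parabolic subgroup $Q=LN$ and every $i$:
\begin{enumerate}[label=(\alph*)]
\item The space $H_i(\fn,V)$ is Hausdorff.
\item The space $H_i(N,V)$ is an admissible locally analytic representation of $L$.
\item There is a spectral sequence of admissible representations of $L$
\[
E^1_{j,i-j}=\cF^L_{L\cap{}^{w_j}P}\Big(H^i(\fn,{}^{w_j}M),\;({}^{w_j}\pi)_{N\cap{}^{w_j}P}\otimes\delta_j\Big)\;\Rightarrow\; H_i(N,V)\;,
\]
where $\delta_j$ is the normalised absolute value of the determinant of the adjoint action on $\Lie(N)/\Lie(N\cap{}^{w_j}P)$.
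\end{enumerate}
\end{thm}

\begin{rem}
By Lemma \ref{lem:twothree}, property (b) passes to every representation obtained from such $V$ by finitely many extensions, kernels of surjections and cokernels of closed embeddings. We make no claim about arbitrary admissible representations.
\end{rem}

\subsubsection{Liouville weights}

Suppose that $G$ is split, with Borel subgroup $B=TN$. For a locally analytic character $\chi$ of $T$, let $I(\chi)$ be the space of locally analytic functions on $G$ with $f(gb)=\chi(b)f(g)$.

\begin{thm}[Propositions \ref{prop:sufficient} and \ref{prop:necessary}]\label{thm:intro-sharp}
For $\lambda\in\ft^*$, the following are equivalent, where $\chi$ runs over all characters, with values in finite extensions of $E$, such that $d\chi+\rho\in W(\lambda+\rho)$.
\begin{enumerate}[label=(\roman*)]
\item For every root $\alpha$, the number $\langle\lambda,\alpha^\vee\rangle$ is of positive type.
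\item The spaces $H_i(\fn,I(\chi))$ and $H_i(N,I(\chi))$ are Hausdorff for all $\chi$ and $i$.
\item The space $H_0(N,I(\chi))$ is Hausdorff for all $\chi$.
\end{enumerate}
\end{thm}

We have not determined the optimal condition for non-minimal parabolics.

\subsection{Organisation of the paper}

After recalling Clark's estimate and the Arens--Michael envelope in \S\ref{sect:prelim}, we introduce $b$-functions for $U(\fg)$-modules in \S\ref{sect:spec}. They come from the Kashiwara--Malgrange filtration \cite{Kas83}, whose relation to Jacquet modules is due to Emerton--Nadler--Vilonen \cite{ENV04}.

The comparison theorem is proved in \S\ref{sect:comp}. As in the restriction algorithm of Oaku--Takayama \cite{OT01}, we truncate a filtered resolution beyond the integer roots of a polynomial. The main work is to show that the infinite tail stays acyclic after completion. For this we make the Casselman--Osborne lemma \cite{CO75} uniform at the level of homotopies. We then invert an operator on the tail by a recursion whose denominators are controlled by a factorial. This last step goes back to \cite{Cla66}; Hauck \cite[\S9.2]{Hau26} uses it in the same way to invert the Sen operator on the tail of a $t$-adic filtration.

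In \S\ref{sect:jacquet}, we apply the theorem at each point of $G/P$ and integrate along the Bruhat cells, following \cite{BZ77}. Theorem \ref{thm:intro-sharp} is proved in \S\ref{sect:sharp}.

\subsection*{Notations and conventions}

The absolute value on $\ol{E}$ satisfies $|p|=1/p$, and $|\cdot|_\infty$ denotes a Euclidean norm. The letter $C$ stands for a constant $\geq 1$ which may change from line to line. Continuous duals are written $(-)'$.

Spaces of compact type are barrelled and stable under closed subspaces, Hausdorff quotients and countable direct sums. The open mapping and closed graph theorems hold between them, and between Fr\'echet spaces; see \cite[\S1.1]{Eme17}. Admissible representations form an abelian category in which all maps are strict with closed image \cite[Prop.\ 6.4]{ST03}, and they are stable under extensions \cite[Lem.\ 2.1.1]{Bre19}.

\section{Preliminaries on Arens--Michael envelopes}\label{sect:prelim}

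The material in this section is standard.

\subsection{Numbers of positive type}

Being of positive type is invariant under $a\mapsto\pm a+k$ for $k\in\Z$. An algebraic number $a$ is of positive type because the product formula bounds $|a-k|^{-1}$ by a polynomial in $|k|_\infty$. On the other hand, $\sum_j p^{e_j}$ is not of positive type if $e_1=1$ and $e_{j+1}=jp^{e_j}$.

\begin{lem}[Clark]\label{lem:clark}
Let $R\in E[X]$ be a nonzero polynomial whose roots are of positive type, and let $k_0\geq0$ be an integer which is at least as large as its integer roots. Put $\varrho_j=\max(1,|R(j)|^{-1})$. Then there is $C$ with $\prod_{k_0<j\leq k}\varrho_j\leq C^k$ for all $k>k_0$.
\end{lem}
\begin{proof}
After factoring $R$ over $\ol{E}$, we may assume that $R=X-a$. Let $j_*\in(k_0,k]$ minimise $|a-j|$. For $j\neq j_*$ in this range, the ultrametric inequality gives $|a-j|\geq|j-j_*|$. Hence
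\[
\prod_{j\neq j_*}\varrho_j\leq|(j_*-k_0-1)!\,(k-j_*)!|^{-1}\leq p^k\;,
\]
and $\varrho_{j_*}\leq C^{1+k}$ by assumption.
\end{proof}

\subsection{Completed modules}

Let $\fh$ be a Lie algebra over $E$ with ordered basis $x_1,\dots,x_d$. On $U(\fh)$, put
\[
\Big\|\sum a_\alpha x^\alpha\Big\|_r=\max_\alpha|a_\alpha|\,r^{\alpha_1+\dots+\alpha_d}\;.
\]
We always take $r\geq1$ at least as large as the absolute values of the structure constants, so that this norm is submultiplicative. The completion for all these norms is $\wh{U}(\fh)$; it is independent of the basis.

The algebra $\wh{U}(\fh)$ is Fr\'echet--Stein and is flat over $U(\fh)$ on both sides, see \cite{Sch13}, \cite{ABW21}. Hence finitely generated submodules of $\wh{U}(\fh)^a$ are closed \cite[\S3]{ST03}. For a finitely generated module $M$, any presentation therefore makes $\wh{M}$ a Fr\'echet space in which $M$ has dense image.

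\begin{lem}\label{lem:germs}
Let $H$ be a locally $F$-analytic group with $\fh=\Lie(H)\otimes_FE$. Let $\fh$ act by right derivatives on the space $\cO_{H,1}$ of germs of $E$-valued locally analytic functions at $1$. For a finitely generated $U(\fh)$-module $M$, evaluation at $1$ gives a bijection
\[
\Hom_{\fh}(M,\cO_{H,1})\cong\wh{M}'\;.
\]
Under it, the derivative of left translation corresponds to the contragredient action.
\end{lem}
\begin{proof}
In the coordinates $\exp(t_1x_1)\cdots\exp(t_dx_d)$, the number $(x^\alpha f)(1)$ is $\alpha!$ times the coefficient of $t^\alpha$ in $f$. Since $p^{-k}\leq|k!|\leq1$, convergent series correspond to linear forms on $U(\fh)$ which are bounded for some $\|\cdot\|_r$. This is the case $M=U(\fh)$, and the general case follows from a finite presentation. For the last claim, the derivative of $f(\exp(-tx))$ at $t=0$ is $-(xf)(1)$.
\end{proof}

\section{Specialisable modules}\label{sect:spec}

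In this section and the next, $\fg$ is any reductive Lie algebra over $E$, and $U=U(\fg)$. We isolate the hypothesis of the comparison theorem and verify it in the two cases we need.

\subsection{Exponents along a parabolic subalgebra}

Let $\fq=\fl\oplus\fn$ be a parabolic subalgebra with a chosen Levi factor, and let $z$ be the sum of the coroots of the roots occurring in $\fn$. This element is central in $\fl$ and defined over $E$. The eigenvalues of $\ad z$ are integers, and the positive, zero and negative eigenspaces add up to $\fn$, $\fl$ and the opposite nilradical $\ol{\fn}$, respectively. Write $U=\bigoplus_jU_j$ for the eigenspace decomposition, and put $U^j=\bigoplus_{i\geq j}U_i$.

The projection $U_0\rightarrow U(\fl)$ along $U_0\cap\fn U=U_0\cap U\ol{\fn}$ restricts to the Harish-Chandra homomorphism of centres
\[
\gamma\colon Z(\fg)\rightarrow Z(\fl)\;,
\]
which is a finite ring map.

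Every graded $U$-module carries an endomorphism $s$, defined as $z-j$ in degree $j$. It is $U$-linear and commutes with all $U$-linear maps of degree zero.

A \emph{good filtration} on a finitely generated module $M$ is one of the form $M^j=U^jM_0$, where $M_0$ is a finite-dimensional generating subspace. Then $\gr M=\bigoplus_jM^j/M^{j+1}$ is a graded $U$-module generated by the image of $M_0$ in degree $0$.

\begin{defi}\label{defi:spec}
A finitely generated $U$-module $M$ is \emph{specialisable} along $(\fq,\fl)$ if its annihilator $\mathfrak{a}$ in $Z(\fg)$ has finite codimension and, for some good filtration, the endomorphism $s$ of $\gr M$ has a minimal polynomial $b$. In that case, let $q$ be the minimal polynomial of $z$ in $Z(\fl)/\gamma(\mathfrak{a})Z(\fl)$. The \emph{exponents} of the filtration are the differences $\beta-\kappa$, where $b(\beta)=q(\kappa)=0$. We say that $M$ is \emph{of positive type} along $(\fq,\fl)$ if the filtration can be chosen so that all exponents are of positive type.
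\end{defi}

\begin{lem}\label{lem:catO}
Let $\fp$ be a parabolic subalgebra containing a Cartan subalgebra $\ft$ of $\fl$, and let $M$ be a finitely generated, locally $\fp$-finite $U$-module. Then $M$ is specialisable along $(\fq,\fl)$, with exponents in $\Lambda(M)+\Z$.
\end{lem}
\begin{proof}
Choose $M_0$ to be $\fp$-stable. Then $b$ divides the minimal polynomial of $z$ on $M_0$. As $z$ is a sum of coroots, the roots of $b$ lie in $\Lambda(M)$.

By Lie's theorem, $M_{\ol{E}}$ has a finite filtration by highest weight modules, so $\mathfrak{a}$ has finite codimension. By Harish-Chandra's theorem, every root of $q$ has the form $\nu(z)$ with $\nu+\rho_1\in W(\lambda+\rho_2)$. Here $\lambda$ is one of these highest weights and $\rho_1,\rho_2$ are the half-sums of two systems of positive roots. Since the $\rho_i$ are integral on coroots, we get $\nu(z)\in\Lambda(M)+\Z$.
\end{proof}

\subsection{Holonomic modules}\label{subsect:hol}

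Let $\mathcal{B}$ be the flag variety of $\fg_{\ol{E}}$. For a dominant parameter $\lambda$, the functor $\Gamma(\mathcal{B},-)$ is exact on quasicoherent modules over the sheaf $\cD_\lambda$ of twisted differential operators, and $U_{\ol{E}}$ surjects onto $\Gamma(\mathcal{B},\cD_\lambda)$, see \cite{BB81}. We call $M$ \emph{holonomic} if $M_{\ol{E}}$ has finite length and each of its simple subquotients is isomorphic to $\Gamma(\mathcal{B},\mathcal{M})$ for a holonomic $\cD_\lambda$-module $\mathcal{M}$ with $\lambda$ dominant.

\begin{prop}\label{prop:hol}
A holonomic module is specialisable along every pair $(\fq,\fl)$.
\end{prop}
\begin{proof}
The condition on $\mathfrak{a}$ is clear. Since $s$ is $U$-linear, it suffices to prove:
\begin{equation}\label{eq:elementwise}
\text{for each $m\in M$, there is a polynomial $b\neq0$ with $b(z)m\in U^1m$.}
\end{equation}
This may be checked over $\ol{E}$. It is also stable under extensions: if $m'=b_1(z)m-um$ with $u\in U^1$, and $b_2(z)m'\in U^1m'$, then $b_2(z)b_1(z)m\in U^1m$. So let $M=\Gamma(\mathcal{B},\mathcal{M})$.

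The grading by $\ad z$ defines an action $a\colon\mathbb{G}_m\times\mathcal{B}\rightarrow\mathcal{B}$. As $\cD_\lambda$ is homogeneous, $a^*\mathcal{M}$ is a holonomic module over $\cD_{\mathbb{G}_m}\boxtimes\cD_\lambda$, with global sections $M[t^{\pm1}]$. Replacing the coordinate $t$ by $t^{-1}$ if necessary, an element $u\in U_j$ acts on this space as $t^{-j}u$, and the vector field $t\partial_t$ acts as $t\frac{d}{dt}+z$.

The direct image of $a^*\mathcal{M}$ to $\mathbb{A}^1\times\mathcal{B}$ is again holonomic. By the existence of $b$-functions along $t=0$ for holonomic modules \cite{Kas83}, applied on a finite open cover of $\mathcal{B}$, there is $b\neq0$ such that $b(t\partial_t)m$ is a section of the subsheaf $t\,\cD_\lambda[t,t\partial_t]\,m$. By exactness of $\Gamma$, the element $b(z)m$ is then a sum of terms $t^{e-j}uz^nm$ with $e\geq1$, $n\geq 0$ and $u\in U_j$. The terms which are constant in $t$ have $j=e\geq1$. This proves \eqref{eq:elementwise}.
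\end{proof}

\begin{prop}\label{prop:alg}
Let $M$ be specialisable along $(\fq,\fl)$, and assume that the pair $(\fg_{\ol{E}},M_{\ol{E}})$ is defined over $\ol{\Q}$. Then the exponents of $M$ are algebraic numbers. In particular, $M$ is of positive type along $(\fq,\fl)$.
\end{prop}
\begin{proof}
We work over $\ol{E}$ and write $\fg_0$ for the given $\ol{\Q}$-form. There is an inner automorphism $A$ of $\fg$ such that $\fq$, $\fl$ and $z$ are defined over $\ol{\Q}$ with respect to the form $A\fg_0$. As $A$ fixes $Z(\fg)$, the roots of $q$ are algebraic. It remains to show that $D(\beta)=0$ for every root $\beta$ of $b$ and every derivation $D$ of the field $\ol{E}$.

Let $D$ act on $\fg$ and $M$ through their given $\ol{\Q}$-structures. Then $D(A)A^{-1}$ is a derivation of $\fg$ which kills the centre, so it equals $\ad\xi$ for some $\xi\in\fg$. The additive operator $\nabla=D-\xi$ on $M$ commutes with $A\fg_0$ and satisfies $\nabla(am)=D(a)m+a\nabla m$ for scalars $a$. Since $U^j$ is spanned by elements of $U(A\fg_0)$, there is $c$ with $\nabla M^j\subseteq M^{j-c}$ for all $j$. Thus $\nabla$ acts on $M^\wedge=\varprojlim_jM/M^j$, commuting with $z$.

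Each element of $M/M^j$ is killed by a finite product $\prod_ib(z-i)$ over distinct integers $i$. In such a product, every root has multiplicity at most $\deg b$. So $M/M^j$ is the sum of its generalised $z$-eigenspaces, these have nilpotence order at most $\deg b$, and the transition maps are surjective on them.

Now let $\beta$ be a root of $b$. After adding an integer, it is an eigenvalue of $z$ on some $M^i/M^{i+1}$. The generalised $\beta$-eigenspace $Y\subseteq M^\wedge$ is therefore nonzero, and there is a least $e\geq1$ with $(z-\beta)^eY=0$. For $y\in Y$, applying $\nabla$ to $(z-\beta)^ey=0$ gives
\[
(z-\beta)^e\,\nabla y=e\,D(\beta)\,(z-\beta)^{e-1}y\;.
\]
This shows first that $\nabla y\in Y$, and then that the left-hand side vanishes. By minimality of $e$, we conclude that $D(\beta)=0$.
\end{proof}

\section{The comparison with algebraic $\fn$-homology}\label{sect:comp}

We keep the notation of \S\ref{sect:spec}. Each element of $\fl$ acts on the complex $\bigwedge^\bullet\fn\otimes\wh{M}$ by an operator which is bounded for each of the defining seminorms. So this is a complex of $\wh{U}(\fl)$-modules.

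\subsection{Completion commutes with $\fn$-homology}

\begin{thm}\label{thm:comp}
Let $M$ be of positive type along $(\fq,\fl)$. Then each $H_i(\fn,M)$ is finitely generated over $U(\fl)$, the differentials of $\bigwedge^\bullet\fn\otimes\wh{M}$ have closed image, and the natural map
\[
\wh{U}(\fl)\otimes_{U(\fl)}H_i(\fn,M)\rightarrow H_i(\fn,\wh{M})
\]
is a topological isomorphism.
\end{thm}

When the conclusion holds, we say that $M$ \emph{satisfies comparison} along $(\fq,\fl)$. The same statements then hold for $H^i(\fn,-)$, because the cochain complex is the chain complex, reindexed and twisted by the character $\det\fn^*$.

\begin{proof}
We may assume that $M\neq0$ and $\fn\neq0$. Fix a good filtration with exponents of positive type, and let $\mathfrak{a},b,q$ be as in Definition \ref{defi:spec}.

\medskip
\emph{Step 1: a filtered resolution.} The Rees ring $\bigoplus_jU^jt^{-j}$ is isomorphic to the noetherian graded ring $U[t]$, where $t$ has degree $-1$. Resolve the Rees module $\bigoplus_jM^jt^{-j}$ by finitely generated graded free modules $P_i[t]$. The differential has the form $\sum_{e\geq0}t^ed_e$ with $d_e\colon P_i\rightarrow P_{i-1}$ being $U$-linear of degree $e$. Both $t$ and $t-1$ act injectively on the Rees module. Hence $(P_\bullet,d_0)$ resolves $\gr M$, and $(P_\bullet,d)$ with $d=\sum_ed_e$ resolves $M$.

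Consider the graded $(U(\fl),U)$-bimodule $U/\fn U=U(\fl)\otimes U(\ol{\fn})$, and put
\[
K_\bullet=U/\fn U\otimes_UP_\bullet\;,\qquad\wh{K}_\bullet=\wh{U}/\fn\wh{U}\otimes_UP_\bullet\;.
\]
We have $H_i(\fn,-)=\Tor_i^U(U/\fn U,-)$, and $\wh{P}_\bullet$ is a resolution of $\wh{M}$ by flat $U$-modules. So $K\rightarrow\wh{K}$ induces the natural map $H_i(\fn,M)\rightarrow H_i(\fn,\wh{M})$. The double complex $\bigwedge^\bullet\fn\otimes\wh{P}_\bullet$ shows that this identification respects the actions of $U(\fl)$ and $\wh{U}(\fl)$.

Let $K_i(k)$ be the part of $K_i$ of degree $-k$. It is finite free over $U(\fl)$ and vanishes for $k\ll0$. The map $d_e$ sends $K_i(k)$ to $K_{i-1}(k-e)$.

Define $\|\cdot\|_r$ using a basis of eigenvectors of $\ad z$, ordered as $\fn$, $\fl$, $\ol{\fn}$. Then $\fn U$ is spanned by monomials, and $\wh{K}_i$ is the completion of $K_i$ for the induced norms. Left multiplication by elements of $U(\fl)$ and all $U$-linear maps between the $P_i$ are bounded for each $\|\cdot\|_r$. A monomial in $K_i(k)$ has at least $(k-c_i)/\omega$ factors, where $c_i$ is a constant and $\omega$ is the largest eigenvalue of $\ad z$ on $\fg$. Consequently, given $i$, $r$ and $C$, there are $r'$ and $C'$ such that
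\begin{equation}\label{eq:absorb}
\max_kC^k\|y_k\|_r\leq C'\|y\|_{r'}\qquad\text{for all }y=\sum_ky_k,\quad y_k\in K_i(k)\;.
\end{equation}

\medskip
\emph{Step 2: uniform homotopies.} Write $s$ also for the operator $1\otimes s$ on $K$. Since $b(s)$ kills $\gr M$, there is a $U$-linear homotopy $h'$ on $P_\bullet$, of degree zero for the grading, with
\[
b(s)=d_0h'+h'd_0\;.
\]
In the same way, each $c\in\mathfrak{a}$ acts on $P_\bullet$ as $d_0h_c+h_cd_0$. The right action of $c$ on $U/\fn U$ is left multiplication by $\gamma(c)$. Write $q(z)=\sum_ja_j\gamma(c_j)$ with $a_j\in Z(\fl)$ and $c_j\in\mathfrak{a}$, and put $h''=\sum_ja_j\otimes h_{c_j}$. Then left multiplication by $q(z)$ on $K$ equals $d_0h''+h''d_0$.

If $u\in U/\fn U$ and $v\in P_i$ have degrees $j$ and $j'$, then
\[
zu\otimes v=ju\otimes v+u\otimes zv=(j+j')\,u\otimes v+u\otimes sv\;.
\]
So left multiplication by $z$ on $K_i(k)$ is $s-k$.

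Let $R(X)$ be the resultant of $b(Y)$ and $q(Y-X)$ with respect to $Y$. Its roots are the exponents of $M$, and
\[
R(X)=A'(X,Y)\,b(Y)+A''(X,Y)\,q(Y-X)
\]
for some $A',A''\in E[X,Y]$. On $K_\bullet(k)$ we therefore have
\begin{equation}\label{eq:homotopy}
R(k)=d_0H_k+H_kd_0\;,\qquad\text{where }H_k=A'(k,s)h'+A''(k,s)h''\;.
\end{equation}
Since $|k|\leq1$, the operator norm of $H_k$ on $(K_i(k),\|\cdot\|_r)$ is bounded by a constant which depends on $i$ and $r$, but not on $k$.

\medskip
\emph{Step 3: the tail is acyclic.} Choose $k_0$ and $\varrho_k$ for $R$ as in Lemma \ref{lem:clark}. Then $K^\circ=\bigoplus_{k\leq k_0}K(k)$ is a subcomplex of $(K,d)$ whose terms are finite free over $U(\fl)$. Its closure in $\wh{K}$ is $\wh{K}^\circ=\wh{U}(\fl)\otimes_{U(\fl)}K^\circ$. We claim that $K/K^\circ$ and its completion $\wh{K}/\wh{K}^\circ$ are acyclic.

Identify $K/K^\circ$ with $\bigoplus_{k>k_0}K(k)$, and let $h$ act on $K(k)$ as $R(k)^{-1}H_k$. With $d_+=d-d_0$, equation \eqref{eq:homotopy} gives
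\[
dh+hd=1+\varepsilon\;,\qquad\varepsilon=d_+h+hd_+\;.
\]
The operator $\varepsilon$ strictly lowers $k$. So the null-homotopic chain map $1+\varepsilon$ has the inverse $\Sigma=\sum_n(-\varepsilon)^n$, and $K/K^\circ$ is acyclic.

Fix $i$ and $r$. The component of $\varepsilon$ from $K_i(k)$ to $K_i(k')$ has norm at most $C\varrho_k\varrho_{k'}$, with $C$ independent of $k$ and $k'$. The restriction of $\varepsilon^n$ to $K_i(k)$ is a sum of products of such components along chains $k>k_1>\dots>k_n>k_0$. Here $n\leq k$, and each $\varrho_j$ occurs at most twice in the resulting bound. The ultrametric inequality and Lemma \ref{lem:clark} give a constant $C_1$ with
\[
\|\Sigma y\|_r\leq C^k\prod_{k_0<j\leq k}\varrho_j^2\cdot\|y\|_r\leq C_1^k\|y\|_r\qquad\text{for }y\in K_i(k)\;.
\]
A bound of the same form holds for $h$. By \eqref{eq:absorb}, both $h$ and $\Sigma$ extend continuously to $\wh{K}/\wh{K}^\circ$. By density, $dh+hd$ remains invertible there, which proves the claim.

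We conclude that $H_i(\fn,M)=H_i(K^\circ)$ is finitely generated. By flatness of $\wh{U}(\fl)$,
\[
H_i(\fn,\wh{M})=H_i(\wh{K}^\circ)=\wh{U}(\fl)\otimes_{U(\fl)}H_i(\fn,M)\;.
\]

\medskip
\emph{Step 4: the topology.} Let $Z\subseteq\bigwedge^i\fn\otimes\wh{M}$ be the Fr\'echet space of cycles. Choose finitely many cycles in $\bigwedge^i\fn\otimes M$ which generate $H_i(\fn,M)$. Together with the differential, they define a continuous map
\[
\wh{U}(\fl)^a\oplus\Big(\bigwedge\nolimits^{i+1}\fn\otimes\wh{M}\Big)\rightarrow Z\;.
\]
By Step 3, it is surjective, hence open. Again by Step 3, the preimage of the boundaries is the sum of the second summand and of the kernel of $\wh{U}(\fl)^a\rightarrow\wh{U}(\fl)\otimes H_i(\fn,M)$. This kernel is finitely generated, hence closed. So the boundaries are closed in $Z$, and the isomorphism of Step 3 is topological.
\end{proof}

Together with Propositions \ref{prop:hol} and \ref{prop:alg}, this proves Theorem \ref{thm:intro-comp}.

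\subsection{Formal and convergent solutions}

In dual form, the theorem says that a convergent cycle which is formally a boundary is the boundary of a convergent chain.

\begin{cor}\label{cor:dual}
Let $M$ satisfy comparison along $(\fq,\fl)$, and put $J=H^i(\fn,M)$. Pairing with cocycles gives a bijection $H_i(\fn,\wh{M}')\cong\wh{J}'$, where $\wh{J}=\wh{U}(\fl)\otimes_{U(\fl)}J$. In particular, a cycle in $\bigwedge^i\fn\otimes\wh{M}'$ is a boundary if and only if it pairs to zero with all cocycles in $\Hom(\bigwedge^i\fn,M)$.
\end{cor}
\begin{proof}
Up to signs, $\bigwedge^\bullet\fn\otimes\wh{M}'$ is the dual of $\Hom(\bigwedge^\bullet\fn,\wh{M})$. The latter is a complex of Fr\'echet spaces whose differentials have closed image. By the open mapping and Hahn--Banach theorems, duality commutes with its cohomology. The last claim follows because $J$ has dense image in $\wh{J}$.
\end{proof}

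\begin{cor}
Let $\fg=\Lie(G)\otimes_FE$, let $M$ be as in Theorem \ref{thm:intro-comp} and let $\Omega\subseteq G$ be compact open. Let $\fg$ act by left derivatives on the space of solutions $\Sol_M(\Omega)=\Hom_U(M,C^{\la}(\Omega,E))$. Then $H_i(\fn,\Sol_M(\Omega))$ is Hausdorff for the nilradical $\fn$ of any parabolic subalgebra.
\end{cor}
\begin{proof}
As $\Omega$ is profinite, a cycle is a boundary as soon as its germ at each $g\in\Omega$ is one. Translate $g$ to $1$, and apply Lemma \ref{lem:germs} and Corollary \ref{cor:dual} to $\Ad(g^{-1})\fn$. The condition at $g$ becomes the vanishing of certain linear combinations of derivatives at $g$, which is a closed condition.
\end{proof}

\section{Jacquet modules of Orlik--Strauch representations}\label{sect:jacquet}

We now prove Theorem \ref{thm:intro-jacquet}. We first show that admissibility of $N$-homology can be checked on the graded pieces of a filtration, and then compute the pieces of the Bruhat filtration.

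\subsection{Exact sequences of Jacquet modules}

Let $V$ be a locally analytic representation of $Q$ of compact type. If $c$ is a Chevalley--Eilenberg cycle and $x\in\Lie(N)$ is small enough, Cartan's formula shows that $\exp(x)c-c$ is, up to sign, the boundary of $x\wedge\sum_kx^kc/(k+1)!$. So $N$ acts smoothly on $H_i(\fn,V)$. As $N$ is a union of compact open subgroups, coinvariants are exact on smooth representations. Short exact sequences therefore give long exact sequences for $H_*(N,-)$.

\begin{lem}\label{lem:twothree}
Let $0\rightarrow V_1\rightarrow V_2\rightarrow V_3\rightarrow0$ be an exact sequence of locally analytic representations of $Q$ of compact type. If $H_*(N,V_j)$ is admissible in all degrees for two values of $j$, then the same holds for the third.
\end{lem}
\begin{proof}
Each term of the long exact sequence has the form $Z/D$, where the space of cycles $Z$ is of compact type. The subspace $D$ is the sum of the boundaries and of the spaces $(n-1)Z$. By smoothness, $n$ may be restricted to a countable dense subset of $N$. So $D$ is the image of a continuous map $\widetilde{D}\rightarrow Z$ from a space of compact type.

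Each arrow $Z_1/D_1\rightarrow Z_2/D_2$ is induced by a continuous map $\widetilde{Z}_1\rightarrow Z_2$, where $\widetilde{Z}_1\rightarrow Z_1$ is a continuous surjection of spaces of compact type. For the connecting map, take for $\widetilde{Z}_1$ the space of chains in $V_2$ whose boundary lies in $V_1$. In particular, all arrows are continuous.

A term $H=Z/D$ belonging to the third representation thus sits in an exact sequence
\[
0\rightarrow A_1\rightarrow H\rightarrow A_2\rightarrow0
\]
of continuous maps with $A_1,A_2$ admissible. The first map is induced by a continuous map $\widetilde{Z}\rightarrow Z$, where $A_1$ is the quotient of $\widetilde{Z}$ by a closed subspace $Y$. Let $Z_0\subseteq Z$ be the closed kernel of the map to $A_2$. Then $\widetilde{Z}\oplus\widetilde{D}\rightarrow Z_0$ is surjective, hence open, and the preimage of $D$ is the closed subspace $Y\oplus\widetilde{D}$. So $D$ is closed. Now $H$ is a locally analytic representation of compact type and an extension of admissible representations, hence admissible.
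\end{proof}

\subsection{Orlik--Strauch representations as sheaves}\label{subsect:os}

We first record an observation on a finite-dimensional locally analytic representation $M_0$ of $P$. Let $x\in\Lie(P)$ be nilpotent, and suppose that $\Ad(t^k)x\rightarrow0$ for some $t\in P$. Then
\begin{equation}\label{eq:unipotent}
\text{$x$ acts nilpotently on $M_0$, and $\exp(x)$ acts by the exponential of this operator.}
\end{equation}
Indeed, the conjugates of the operator tend to zero, so its characteristic polynomial is that of zero. The second claim holds for $\Ad(t^k)x$ with $k\gg0$, and hence for $x$.

For $M\in\cO^P$ and $\pi$ as in the introduction, the Orlik--Strauch representation is
\[
\cF_P^G(M,\pi)=\{f\in\Hom_U(M,C^{\la}(G,\pi)):f(m)(gy)=y^{-1}f(ym)(g)\text{ for all }y\in P\}\;.
\]
Here $\pi$ has its finest locally convex topology, $U$ acts by right derivatives, and $G$ acts by left translation. Restriction to a finite-dimensional $P$-stable generating subspace $M_0$ identifies it with a closed subrepresentation of $\Ind_P^G(M_0^*\otimes\pi)$. By \eqref{eq:unipotent}, the inducing representation has a finite filtration by admissible representations of the Levi quotient. So $\cF_P^G(M,\pi)$ is admissible by \cite[Prop.\ 2.1.2]{Eme07}.

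The same formula defines a sheaf on $G/P$. More generally, let $H_1\subseteq H$ be a closed analytic subgroup of a locally $F$-analytic group, let $J$ be a finitely generated $U(\fh)$-module with a compatible, locally finite, locally analytic action of $H_1$, and let $\tau$ be a smooth representation of $H_1$. We write $\mathcal{S}_{H_1}^H(J,\tau)$ for the sheaf on $H/H_1$ defined by the formula.

\begin{lem}\label{lem:stalk}
The stalk of $\mathcal{S}_{H_1}^H(J,\tau)$ at the base point is $\Hom_{\fh}(J,\cO_{H,1})\otimes\tau$.
\end{lem}
\begin{proof}
Choose finite-dimensional $H_1$-stable spaces of generators and of relations for $J$. A locally analytic function with values in $\tau$ locally takes values in a finite-dimensional subspace. So taking germs at $1$ maps the stalk injectively to the stated space.

Conversely, represent a germ on a product $Y\times H_2$, where $Y$ is a small transversal to $H_1$ and $H_2\subseteq H_1$ is a small open subgroup. After shrinking both, its $\fh_1$-equivariance integrates to $H_2$-equivariance. It then extends uniquely to an $H_1$-equivariant map on $YH_1$. The relations hold near $Y$, hence on $YH_1$ by equivariance.
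\end{proof}

\subsection{The geometric lemma}

Keep the representatives $w_j$ from the introduction. The groups $L$ and ${}^{w_j}P$ both contain the centraliser of $S$, and hence a common maximal torus. By Lemma \ref{lem:catO} and Theorem \ref{thm:comp}, a Diophantine module thus satisfies the hypothesis of the following result.

\begin{thm}\label{thm:jacquet}
Let $M\in\cO^P$, and assume that each ${}^{w_j}M$ satisfies comparison along $(\fq,\fl)$. Then assertions (a), (b) and (c) of Theorem \ref{thm:intro-jacquet} hold for $V=\cF_P^G(M,\pi)$.
\end{thm}
\begin{proof}
Put $\mathcal{V}=\mathcal{S}_P^G(M,\pi)$, and let $\mathcal{H}_i$ be the $i$-th homology sheaf of $\bigwedge^\bullet\fn\otimes\mathcal{V}$. Let $O_j=Qw_jP/P$, and let $V_j\subseteq V$ consist of the sections supported in $O_1\cup\dots\cup O_j$. The germ of $f$ at $gP$ vanishes if and only if $f(m)(g)=0$ for all $m\in M$, so $V_j$ is closed. Compactly supported sections are exact on locally profinite spaces. Hence
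\[
V_j/V_{j-1}=\Gamma_c(O_j,\mathcal{V}|_{O_j})\qquad\text{and}\qquad H_i(\fn,V_j/V_{j-1})=\Gamma_c(O_j,\mathcal{H}_i|_{O_j})\;.
\]

Fix $j$. Conjugating $(P,M,\pi)$, we may assume that $w_j=1$. Write $O=O_j$, $\delta=\delta_j$, $P_L=L\cap P$ and $N_P=N\cap P$. Then $Q\cap P=P_L\ltimes N_P$ and $O=Q/(Q\cap P)$, and $P_L$ is a parabolic subgroup of $L$.

Put $J=H^i(\fn,M)$. The Lie algebra $\fn$ acts trivially on $J$. Some element of $S$ contracts $\Lie(N)$, so $N_P$ acts trivially as well by \eqref{eq:unipotent}. By hypothesis, $J$ is finitely generated over $U(\fl)$, so $J\in\cO^{P_L}$. By Jacquet's theorem, $\pi_{N_P}$ is an admissible representation of the Levi quotient of $P_L$.

\medskip
\emph{Step 1: the homology sheaf.} For a chain $c=x\otimes f$ and a cochain $\omega\in\Hom(\bigwedge^i\fn,M)$, put $\langle c,\omega\rangle=f(\omega(x))(1)\in\pi$. Extend this bilinearly, and define
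\[
\Phi(c)(\omega)(g)=\langle g^{-1}c,\omega\rangle\qquad\text{for }g\in Q\;,
\]
where $Q$ acts diagonally on chains. This is a locally analytic function of $g$. If $c$ is a cycle along $O$ and $\omega$ is a cocycle, it depends only on their classes. We have $\langle-xc,\omega\rangle=\langle c,x\omega\rangle$ for $x\in\fq$, and $\langle y^{-1}c,\omega\rangle=y^{-1}\langle c,y\omega\rangle$ for $y\in Q\cap P$. So $\Phi$ is a $Q$-equivariant map of sheaves
\[
\Phi\colon\mathcal{H}_i|_O\rightarrow\mathcal{W}=\mathcal{S}^Q_{Q\cap P}(J,\pi)\;.
\]
Germs on $Q$ which are killed by $\fn$ are the same as germs on $L$. By Lemmas \ref{lem:germs} and \ref{lem:stalk}, the stalk of $\Phi$ at the base point is therefore the map $H_i(\fn,\wh{M}')\otimes\pi\rightarrow\wh{J}'\otimes\pi$. This is bijective by Corollary \ref{cor:dual}. As $Q$ acts transitively on $O$, the map $\Phi$ is an isomorphism.

Assertion (a) follows. Indeed, a cycle $c\in\bigwedge^i\fn\otimes V$ is a boundary if and only if its class vanishes in every stalk of $\mathcal{H}_i$. This says that $\Phi(c)(\omega)(g)=0$ for all $j$, $\omega$ and $g$, which is a closed condition.

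\medskip
\emph{Step 2: integration along the fibres.} Let $f\in\Gamma_c(O,\mathcal{W})$, $\omega\in J$ and $l\in L$. The function $n\mapsto f(\omega)(ln)$ has zero derivative, so it lies in the smooth compact induction $\ind_{N_P}^N\pi$. Fix a $\Q$-valued invariant measure on $N/N_P$. Projecting to $\pi_{N_P}$ and integrating gives the standard isomorphism
\begin{equation}\label{eq:coinv}
\int\colon\big(\ind_{N_P}^N\pi\big)_N\cong\pi_{N_P}\;.
\end{equation}
We put $\Psi(f)(\omega)(l)=\int f(\omega)(ln)\,dn$. Locally in $l$, this is a fixed finite sum. It is $\fl$-equivariant in $\omega$, because $\Ad(n^{-1})x\equiv x$ modulo $\fn$ for $x\in\fl$. For $y\in P_L$, the substitution $n\mapsto yny^{-1}$ gives
\[
\Psi(f)(\omega)(ly)=\delta(y)^{-1}y^{-1}\Psi(f)(y\omega)(l)\;.
\]
So $\Psi$ defines an $L$-equivariant map $\Gamma_c(O,\mathcal{W})_N\rightarrow\cF^L_{P_L}(J,\pi_{N_P}\otimes\delta)$.

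To see that it is bijective, we may work over a compact open subset $\Omega\subseteq L/P_L$ with an analytic section $\sigma\colon\Omega\rightarrow L$. Put $A=\mathcal{S}^L_{P_L}(J,1)(\Omega)$. Restrict sections along $(x,n)\mapsto\sigma(x)n$. By Lemma \ref{lem:stalk} and compactness, this identifies the compactly supported sections of $\mathcal{W}$ above $\Omega$ with $A\otimes\ind_{N_P}^N\pi$. It identifies the target with $A\otimes\pi_{N_P}$, and $\Psi$ with $1\otimes\int$. In particular, $\Psi$ is surjective.

An element $f$ of the kernel is a finite sum $\sum a_k\otimes\varphi_k$ with $\int\varphi_k=0$. By \eqref{eq:coinv}, the $\varphi_k$ are killed by averaging over any sufficiently large compact open subgroup of $N$. Above $x\in\Omega$, averaging $f$ over $N_0$ amounts to averaging the $\varphi_k$ over $\sigma(x)^{-1}N_0\sigma(x)$. As $\sigma(\Omega)$ is compact, the average of $f$ over a large $N_0$ vanishes. So $f$ is zero in the coinvariants.

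\medskip
\emph{Step 3: continuity.} We have constructed an $L$-equivariant bijection
\begin{equation}\label{eq:graded}
\Psi\circ\Phi\colon H_i(N,V_j/V_{j-1})\rightarrow\cF^L_{P_L}(J,\pi_{N_P}\otimes\delta)\;.
\end{equation}
Let $Z$ be the space of cycles in $\bigwedge^i\fn\otimes V_j/V_{j-1}$. Fix $\omega\in J$, $l\in L$ and a linear form $\eta$ on $\pi_{N_P}$. The linear form $c\mapsto\eta(\Psi\Phi(c)(\omega)(l))$ on $Z$ is the pointwise limit of a sequence of Riemann sums, each of which is continuous. As $Z$ is barrelled, it is continuous. These linear forms separate the points of the target. By the closed graph theorem, $\Psi\circ\Phi$ is continuous on $Z$. So the source of \eqref{eq:graded} is Hausdorff, and \eqref{eq:graded} is a topological isomorphism by the open mapping theorem.

Thus all $H_i(N,V_j/V_{j-1})$ are admissible. Assertion (b) follows from Lemma \ref{lem:twothree} by induction on $j$. The long exact sequences of the filtration $(V_j)_j$ form an exact couple of admissible representations, and its spectral sequence is the one in (c).
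\end{proof}

\section{Principal series with Liouville weights}\label{sect:sharp}

In this section, $G$ is split and $Q=B=TN$. Let $W$ be the Weyl group and $\mathsf{R}\subseteq\ft^*$ the root lattice. We have $I(\chi)=\cF_B^G(U\otimes_{U(\mathfrak{b})}\chi,1)$. Condition (i) of Theorem \ref{thm:intro-sharp} depends only on the orbit $W(\lambda+\rho)$, and (ii) implies (iii). So the theorem follows from the two propositions below.

\subsection{Sufficiency}

Condition (i) concerns the numbers $\langle\lambda,\alpha^\vee\rangle$ but not their sums. To get by with it, we replace the grading by $z$ with the grading by the root lattice.

\begin{prop}\label{prop:sufficient}
Assume that $\langle d\chi,\alpha^\vee\rangle$ is of positive type for every root $\alpha$. Then all $H_i(\fn,I(\chi))$ are Hausdorff, and all $H_i(N,I(\chi))$ are Hausdorff and finite-dimensional.
\end{prop}
\begin{proof}
Let $M$ be a Verma module for a Borel subalgebra containing $\ft$, with half-sum of positive roots $\rho'$ and highest weight $\lambda\in W(d\chi)$. By Theorem \ref{thm:jacquet}, it suffices to show that $M$ satisfies comparison along $(\mathfrak{b},\ft)$. Finite-dimensionality then follows because $H^i(\fn,M)$ is finitely generated and locally finite over $U(\ft)$.

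Grade $M$ by $\mathsf{R}$, with its generator in degree $0$. Let $P_\bullet$ be its Chevalley--Eilenberg resolution, which is finite, free and $\mathsf{R}$-graded. Form $K$ as in the proof of Theorem \ref{thm:comp}. Now $d=d_0$, and $K=\bigoplus_\mu K[\mu]$ as a complex. The piece $K(k)$ is the sum of the finitely many nonzero $K[\mu]$ with $\mu(z)=-k$, and these satisfy $|\mu|_\infty\leq C(1+|k|_\infty)$.

For $x\in\ft$, let $s_x$ act on the part of $P_\bullet$ of degree $\mu$ as $x-\mu(x)$. As in Step 2 of that proof, $s_x-\lambda(x)$ is null-homotopic, and left multiplication by $x$ on $K[\mu]$ is $s_x+\mu(x)$. Let $c_1,\dots,c_l$ generate the annihilator of $M$ in $Z(\fg)$, and regard $\phi_j=\gamma(c_j)$ as a polynomial on $\ft^*$. Left multiplication by $\phi_j$ is null-homotopic, and it acts on $K[\mu]$ as $\phi_j(s+\mu)$. Moreover, $\phi_j(s+\mu)-\phi_j(\lambda+\mu)$ is a combination of the $s_x-\lambda(x)$ whose coefficients are polynomials in $s$ and $\mu$. So the scalar $\phi_j(\lambda+\mu)$ is null-homotopic on $K[\mu]$, by a homotopy whose norm for $\|\cdot\|_r$ is bounded independently of $\mu$.

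The common zero set of the $\phi_j$ is the finite set $Y=W(\lambda+\rho')+\rho$. For each point of $Y$, choose one coordinate function minus its value at that point. By the Nullstellensatz, a power of the product of these functions lies in the ideal $(\phi_1,\dots,\phi_l)$. There are only finitely many such products, and $\lambda+\mathsf{R}$ is $p$-adically bounded. Hence
\[
\max_j|\phi_j(\lambda+\mu)|\geq C^{-1}\operatorname{dist}(\lambda+\mu,Y)^C\;.
\]
Since $\rho+\rho'\in\mathsf{R}$, Lemma \ref{lem:weyl} below, applied to $\nu=\lambda+\rho'$, bounds the right-hand side from below by $C^{-1-|\mu|_\infty}$ whenever $\lambda+\mu\notin Y$.

So for large $k$, the complex $K(k)$ has a contracting homotopy, independent of $r$, whose norm for $\|\cdot\|_r$ is at most $C(r)^k$. By \eqref{eq:absorb}, both $K/K^\circ$ and $\wh{K}/\wh{K}^\circ$ are acyclic for large $k_0$. The rest of the proof of Theorem \ref{thm:comp} uses nothing else.
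\end{proof}

It remains to supply the Diophantine estimate. Fix a $W$-invariant ultrametric norm $\|\cdot\|$ on $\ft^*$.

\begin{lem}\label{lem:weyl}
Let $\nu\in\ft^*$ be such that all $\langle\nu,\alpha^\vee\rangle$ are of positive type. There is $C$ such that, for all $w\in W$ and $\mu\in\mathsf{R}$, the number $\epsilon=\|\nu+\mu-w\nu\|$ is either zero or at least $C^{-1-|\mu|_\infty}$.
\end{lem}
\begin{proof}
Suppose that $\epsilon>0$. Consider the element $\sigma(x)=wx-\mu$ of the affine Weyl group $W\ltimes\mathsf{R}$, and let $n$ be the order of $w$. As $\sigma$ is an isometry, $\|\sigma^k\nu-\nu\|\leq\epsilon$ for all $k$. The map $\sigma^n$ is the translation by some $\mu_0\in\mathsf{R}$ with $|\mu_0|_\infty\leq C|\mu|_\infty$. If $\mu_0\neq0$, then $\epsilon\geq\|\mu_0\|\geq C^{-1}|\mu_0|_\infty^{-1}$, and we are done.

Otherwise $\sigma^n=1$. The averages $\nu'=\frac1n\sum_{k<n}\sigma^k(\nu)$ and $x_0=\frac1n\sum_{k<n}\sigma^k(0)$ are fixed by $\sigma$. We have $\|\nu'-\nu\|\leq C\epsilon$, and $x_0$ is rational with $|x_0|_\infty\leq C|\mu|_\infty$. The fixed locus of $\sigma$ is an affine subspace defined over $\Q$. Its pointwise stabiliser in $W\ltimes\mathsf{R}$ is generated by the reflections which it contains \cite[Ch.\ V, \S3.3]{Bou68}. So $\sigma$ is a product of reflections in hyperplanes $\langle x,\alpha^\vee\rangle=k$, with $k\in\Z$, which contain both $\nu'$ and $x_0$. For these, $|k|_\infty\leq C|\mu|_\infty$. Since $\sigma\nu\neq\nu$, one of the hyperplanes does not contain $\nu$, and for it
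\[
0<|\langle\nu,\alpha^\vee\rangle-k|=|\langle\nu-\nu',\alpha^\vee\rangle|\leq C\epsilon\;.
\]
The claim follows since $\langle\nu,\alpha^\vee\rangle$ is of positive type.
\end{proof}

\subsection{Necessity}

\begin{prop}\label{prop:necessary}
Assume that $\langle\lambda,\alpha^\vee\rangle$ is not of positive type for some root $\alpha$. After a finite extension of $E$, there is a character $\chi$ with $d\chi+\rho\in W(\lambda+\rho)$ such that neither $H_0(\fn,I(\chi))$ nor $H_0(N,I(\chi))$ is Hausdorff.
\end{prop}
\begin{proof}
We may replace $\alpha$ by $-\alpha$, and the pair $(\lambda+\rho,\alpha)$ by a Weyl conjugate. So assume that $\alpha$ is simple and that $a=\langle\lambda,\alpha^\vee\rangle$ satisfies
\[
a\notin\Z\qquad\text{and}\qquad\liminf_{k\rightarrow+\infty}|a-k|^{1/k}=0\;.
\]
Enlarging $E$, choose $\chi$ with $d\chi=\lambda$, and put $V=I(\chi)$.

Let $P_\alpha\supseteq B$ be the parabolic subgroup attached to $\alpha$, and let $x$ be a coordinate on the root group of $-\alpha$. Restricting to this root group and taking the germ at $x=0$ defines a map $\operatorname{res}\colon V\rightarrow E\{x\}$ to convergent power series. It is invariant under the unipotent radical of $P_\alpha$. By the Gauss decomposition in $\mathrm{SL}_2$, the root group of $\alpha$ and its generator $e$ act on $E\{x\}$ by
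\[
(u_t\varphi)(x)=(1-tx)^a\,\varphi\Big(\frac{x}{1-tx}\Big)\;,\qquad e\,x^k=(k-a)x^{k+1}\;.
\]
We have $u_t\varphi-\varphi=e\int_0^tu_s\varphi\,ds$, where the termwise integral is again a convergent series. So $\operatorname{res}$ maps the subspace $D=\fn V+\sum_{n\in N}(n-1)V$ into $e\,E\{x\}$.

Extend $x$ to a function on the opposite unipotent group $\ol{N}$ by projecting along the unipotent radical of the parabolic opposite to $P_\alpha$. That radical is normalised by the root group of $\alpha$. So the formula for $e$ remains valid on the big cell for functions which locally depend only on $x$. Let $\Omega\subseteq\ol{N}$ be a compact open neighbourhood of $1$ on which $|x|<1$. Define $f_m\in V$, supported in $\Omega B$, by $f_m|_\Omega=\sum_{k<m}x^k/(k-a)$. Then $ef_m$ converges in $V$ to the element $f$ supported in $\Omega B$ with $f|_\Omega=\sum_{k\geq0}x^{k+1}$.

The only formal solution of $e\varphi=\operatorname{res}(f)$ is $\varphi=\sum_kx^k/(k-a)$, which has radius of convergence zero. So $f$ lies in the closure of $\fn V$, but not in $D$. Hence neither $\fn V$ nor $D$ is closed.
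\end{proof}

\end{document}
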